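\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\C{{\bf C}}
\def\re{{\rm Re}\,}
\def\im{{\rm Im}\,}
\def\E{{\cal E}}
\def\LL{{\cal L}}
\def\RS{Rayleigh-Schr\"o\-din\-ger}
\def\pf{\par\noindent{\it Proof.} }
\def\qed{\hfill$\Box$\par\medskip}
\begin{document}
\title{The Bender-Wu Conjecture for Anharmonic Oscillators of Arbitrary Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
It is shown that all the eigenvalues of an anharmonic oscillator of any odd degree are branches of one analytic function of the coupling constant. In even degree the same holds for the eigenvalues of given parity. Every even permutation of finitely many of these levels is produced by analytic continuation at arbitrarily small coupling.
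\end{abstract}

\section{Introduction and statement of the results}

In 1969 Bender and Wu \cite{BW} conjectured that the levels of given parity of the quartic oscillator are analytic continuations of one another in the coupling constant, and that they are exchanged at square-root branch points accumulating at zero coupling. We study this question for
\begin{equation}\label{H}
H(\beta)=p^2+U(x)+\beta W(x),\qquad p=-i\,d/dx .
\end{equation}
Here $U$ and $W$ are real monic polynomials of degrees $M$ and $N$, with $M$ even and $N>M\ge2$. We consider two cases. In the {\em odd case} $N$ is odd, and nothing else is assumed. In the {\em even case} $U$ and $W$ are even functions, and a parity of the eigenfunctions is fixed once and for all. The two cases include all the oscillators $p^2+x^2+\beta x^N$, $N\ge3$.

Let $\LL$ be the Riemann surface of $\log\beta$ and $\LL_r=\{\beta\in\LL:|\beta|<r\}$. For $\beta\in\LL$ introduce the Stokes sectors
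\begin{equation}\label{S}
S_+:\ \Big|\arg x+\frac{\arg\beta}{N+2}\Big|<\frac{\pi}{N+2},\qquad
S_-:\ \Big|\arg x-\pi-\frac{\pi-\arg\beta}{N+2}\Big|<\frac{\pi}{N+2}.
\end{equation}
We call $E$ an eigenvalue of $H(\beta)$ if $H(\beta)\psi=E\psi$ has a solution $\psi\ne0$ which decays in $S_+$ and either decays in $S_-$ (odd case) or has the chosen parity (even case). For $0<\arg\beta<\pi$ this is the eigenvalue problem in $L^2(\R)$, and elsewhere it is the analytic continuation of that problem. The earlier results which concern us are the following.
\begin{enumerate}
\item For $p^2+x^2+\beta x^N$ each harmonic level $2j+1$ gives rise to an eigenvalue $E_j(\beta)$, which is the Borel-Leroy sum of its \RS\ series (\cite{GGS} for even $N$, \cite{CGM} for odd $N$). For odd $N$, Caliceti \cite{Ca} continued $E_j$ near $\beta=0$ to $-(N-2)\pi/4<\arg\beta<(N+2)\pi/4$. She also proved that the series determines, by distributional Borel summation, the resonance $E_j(\beta)$ at small real $\beta$.
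\item For the quartic oscillator \cite{LMSW,Sim} and the cubic one \cite{GM} the levels do not cross in the cut plane of $\beta$, respectively of $\beta^2$. The crossings on the other sheets were studied numerically \cite{Sh,Al} and by the exact WKB method \cite{DP,DT}.
\item Eremenko and Gabrielov proved that the levels of given parity of the quartic oscillator form one analytic function \cite{EG1}, and obtained the analogous theorem for the cubic oscillator \cite{EG2}. Alexandersson and Gabrielov \cite{AG} extended the method to any degree when {\em all} the coefficients of the potential are allowed to vary.
\end{enumerate}
The proofs in Item 3 use Nevanlinna's parametrization of the potentials by asymptotic values, and they need a family which can be described in terms of these values. No such description is available for $x^2+\beta x^N$ with $N\ge5$, and to our knowledge the conjecture has remained open in all these degrees. In particular it was not known whether the functions $E_j$ of Item 1 are related to one another, nor whether their continuations exhaust the spectrum. We prove:

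\begin{theorem}\label{T.1}
Let $H(\beta)$ be given by (\ref{H}), in the odd or in the even case, and let $r>0$ be arbitrary.
\begin{itemize}
\item[(i)] The eigenvalues of $H(\beta)$, $\beta\in\LL_r$, are the branches of a single analytic function, whose singularities are algebraic and lie above a discrete subset of $\LL_r$.
\item[(ii)] Let $\beta_0\in\LL_r$ lie outside a discrete set. Every even permutation of finitely many eigenvalues of $H(\beta_0)$ is obtained by continuation along a closed path in $\LL_r$. In particular any $m$ distinct eigenvalues can be continued simultaneously into any other $m$, in any order.
\item[(iii)] For every $\delta>0$ the function has infinitely many square-root branch points with $|\beta|<\delta$, $|\arg\beta-\pi|<\delta$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{C.1}
\begin{itemize}
\item[(a)] For $p^2+x^2+\beta x^N$, the analytic continuation of the Borel-Leroy sum of any one \RS\ series yields all the eigenvalues and resonances (of the same parity, if $N$ is even) for all $\beta\in\LL$.
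\item[(b)] The branches in Theorem \ref{T.1} are algebraically independent over the field of meromorphic functions on $\LL_r$.
\end{itemize}
\end{corollary}

\begin{remark}
{\rm Since $r$ is arbitrary, the connection between the levels is a property of the singularity at $\beta=0$. This localization and statement (ii) go beyond the connectedness theorems of \cite{EG1,EG2} also for $N=3,4$.}
\end{remark}

The proof has three steps. In Section 2 we describe the large eigenvalues and show that no finite set of levels is invariant under continuation. In Section 3 we construct a path which leads every large eigenvalue close to the top of the barrier of the unstable real potential, where three turning points become linked. In Section 4 we show that the levels are exchanged there, and we determine the resulting group up to index two. The role of linked turning points in level crossing was recognized, for the quartic and cubic oscillators, in \cite{BW,DP,DT}. We shall need only the leading order of the WKB approximation.

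\section{Quantization conditions and large eigenvalues}

By Sibuya's theory (\cite{Sib}, Ch.~2) the solutions $\psi_\pm$ which decay in $S_\pm$ are unique up to a factor and can be chosen holomorphic in $(\beta,E)\in\LL\times\C$. In the even case $\psi_-$ denotes instead the solution of the chosen parity. The eigenvalues are the zeros of the Wronskian $D(\beta,E)$ of $\psi_-$ and $\psi_+$, and we call them simple when they are simple zeros in $E$. The problem has period $2\pi(N+2)$ in $\arg\beta$. We may therefore work on the quotient $\Omega_r$ of $\LL_r$, which is a punctured disk in the variable $\beta^{1/(N+2)}$.

We set
$$
\mu=\frac{M}{N-M},\qquad \nu=\frac{M+2}{2(N-M)} .
$$
In the odd case let $\varphi_0=\pi/2$ and $\gamma=1/2$. In the even case let $\varphi_0=0$, with $\gamma=1/4$ for even eigenfunctions and $\gamma=3/4$ for odd ones. The first aim of this section is the following.

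\begin{theorem}\label{T.2}
For every $r>0$ there are constants $c_1,c_2>0$ and holomorphic functions $\E_n(\beta)$ on the annuli $\{\beta\in\Omega_r: n|\beta|^\nu>c_1\}$ with these properties. For each $\beta\in\Omega_r$ the numbers $\E_n(\beta)$, $n>c_1|\beta|^{-\nu}$, are distinct simple eigenvalues. All the other eigenvalues satisfy $|E|\le c_2|\beta|^{-\mu}$.
\end{theorem}

After scaling, we shall always deal with an equation
\begin{equation}\label{Q}
\psi''(y)+k^2Q(y)\psi(y)=0,\qquad k\to+\infty,
\end{equation}
where $Q$ is a polynomial of degree $N$. The scaled sectors are still called $S_\pm$. Let $w=\int\sqrt Q\,dy$. A {\em trajectory} is a curve on which $\im w$ is constant. Three trajectories issue from a simple zero of $Q$, and they divide a neighbourhood of it into three sectors of angle $2\pi/3$.

A piecewise smooth path avoiding the zeros is {\em progressive} if $\im(\sqrt Q\,\dot y)$ has a constant strict sign. For a smooth path this means $Q\dot y^2\notin[0,\infty)$. An unbounded end of such a path is required to have a limiting tangent direction inside an open Stokes sector.

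\begin{definition}\label{D.adm}
A {\em connection} is a finite arc of trajectory with no zero of $Q$ in its interior. If it ends at a simple zero, a {\em tail} at that end is a path from the zero to infinity, progressive after its initial point, which leaves through the sector not adjacent to the connection.

Suppose that a connection joins a point $a$ to a simple zero $b$. In the odd case we require $a$ to be a simple zero with a tail ending in $S_-$. In the even case we require $a=0$ and $Q(0)\ne0$. We then say that
\begin{itemize}
\item $Q$ is {\em admissible} if there is a tail at $b$ ending in $S_+$;
\item $Q$ is a {\em junction} if a second connection joins $b$ to a simple zero $c\neq a$, at which there is a tail ending in $S_+$.
\end{itemize}
We put $A=\int_a^b\sqrt Q\,dy$ and $B=\int_b^c\sqrt Q\,dy$, with the signs which make them positive, and we continue them holomorphically to nearby polynomials.
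\end{definition}

\begin{remark}\label{R.geo}
{\rm (I) If two progressive arcs meet at a simple zero at an angle larger than $2\pi/3$, they lie in different sectors. The function $w$ maps the union of these two sectors and of the trajectory between them onto a slit neighbourhood of a point. Hence a small detour joins the two arcs into one progressive path.

(II) Trajectories issuing from a simple zero depend continuously on $Q$. Therefore a connection persists under small holomorphic perturbations for which its integral remains real. Indeed, the perturbed trajectory from $b$ comes close to $a$ and satisfies $\im\int_a^y\sqrt Q=0$, so it reaches $a$. Tails persist as well when the degree of $Q$ is fixed.}
\end{remark}

We now recall two classical facts (\cite{Ol}, Ch.~6, \S11 and Ch.~11, \S9; \cite{Fe}, Ch.~3). They hold uniformly for $Q$ in a small neighbourhood of a given polynomial $Q_0$ of degree $N$. We write $[1]$ for $1+O(1/k)$. A solution {\em has the form} $Q^{-1/4}e^{\pm ikw}$ at a point if its value and derivative there are $[1]Q^{-1/4}e^{\pm ikw}$ and $\pm ik[1]Q^{1/4}e^{\pm ikw}$.
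\begin{itemize}
\item[(W1)] Such a form propagates along any progressive path of $Q_0$, in the direction in which the exponential increases. If the path comes from infinity, the solution which decays at that end has this form along the path, after normalization.
\item[(W2)] At a simple zero $b$ there are three solutions $f_0,f_1,f_2$, one for each sector, with $f_0+f_1+f_2=0$. Let $w=\int_b^y\sqrt Q$. Up to a constant of modulus one, $f_j$ has the form $Q^{-1/4}e^{\pm ikw}$ which is small in sector $j$. This holds on compact subsets of a fixed disk about $b$, cut along the trajectory not adjacent to sector $j$. Near a trajectory, on which we take $w>0$, the solutions of the two adjacent sectors have the forms $Q^{-1/4}e^{\pm i(kw-\pi/4)}$, up to a common constant.
\end{itemize}

\begin{lemma}\label{L.wkb}
The following holds for all $Q$ in a neighbourhood of $Q_0$ and all large $k$.
\begin{itemize}
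\item[(a)] If a progressive path of $Q_0$ joins $S_+$ to $S_-$ (odd case) or to $0$ (even case), then $D\ne0$.
\item[(b)] Let $Q_0$ be admissible and $u=kA-\pi\gamma$. Up to a holomorphic factor without zeros,
\begin{equation}\label{BS}
D=e^{2iu}-1+O(1/k)\,(1+|e^{2iu}|).
\end{equation}
\item[(c)] Let $Q_0$ be a junction, $u=kA-\pi\gamma$ and $v=kB-\pi/2$. Up to a holomorphic factor without zeros,
\begin{equation}\label{J}
D=X+Y-1+O(1/k)\,(1+|X|+|Y|),\qquad X=e^{\pm2iu},\quad Y=e^{\pm2iv},
\end{equation}
where the two signs depend only on $Q_0$.
\end{itemize}
\end{lemma}
\pf
(a) By (W1), in the odd case $\psi_+$ and $\psi_-$ have forms with opposite exponents at a point of the path. In the even case $\psi_+(0)\psi_+'(0)\ne0$.

(b) Let $f,\tilde f$ be the solutions (W2) at $b$ for the sectors adjacent to the connection, with forms $Q^{-1/4}\exp(\mp i(k\int_y^b\sqrt Q-\pi/4))$. In the variable $w$, a compact piece of the connection without zeros has a thin rectangle as a neighbourhood. By (W1), applied to slightly inclined segments of this rectangle, both forms hold in a fixed neighbourhood of that piece. We claim that, with a holomorphic normalization,
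\begin{equation}\label{left}
\psi_-=[1]e^{iu}f+[1]e^{-iu}\tilde f .
\end{equation}
In the even case this follows by imposing the condition at $0$.

In the odd case let $f^a_j$ be the solutions (W2) at $a$, the tail lying in sector $0$. Normalize $\psi_-$ at a fixed point of the tail near $a$, so that it has there the same form as $f_0^a$. Wronskians computed at this point give
$$
\psi_-=[1]f^a_0+O(e^{-c_0k})f^a_1=-[1]f^a_1-[1]f^a_2
$$
for some $c_0>0$. Up to a common constant, $f_1^a$ and $f_2^a$ have the forms $Q^{-1/4}\exp(\pm i(k\int_a^y\sqrt Q-\pi/4))$ near the middle of the connection. These are the forms of $e^{iu}f$ and $e^{-iu}\tilde f$.

Now expand $f_1^a,f_2^a$ in the basis $f,\tilde f$. The Wronskian of two solutions with opposite exponents is given by their forms, up to a factor $[1]$. The Wronskian of two solutions with the same exponent is $O(e^{-c_0k})$, for a smaller $c_0$, as we see by evaluating it on the side of the connection where both are small. We shrink the neighbourhood of $Q_0$ so that $|\im A|<c_0/2$. The exponentially small terms are then absorbed in the factors $[1]$, and (\ref{left}) follows.

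The argument used for the tail at $a$ also gives $\psi_+=[1]f+[1]\tilde f$. Taking the Wronskian we obtain (\ref{BS}).

(c) Number the sectors at $b$ so that sector $0$ lies between the two connections and sector $1$ is adjacent to the first one. By (\ref{left}), applied to each connection, $\psi_-$ is proportional to $[1]Xf_0+[1]f_1$ and $\psi_+$ to $[1]Yf_0+[1]f_2$. Since $f_0+f_1+f_2=0$, the pairs $(f_0,f_1)$, $(f_1,f_2)$, $(f_2,f_0)$ have the same Wronskian. This gives (\ref{J}).
\qed

In the even case $\lambda-\alpha_1y^M-\alpha_2y^N$ is clearly admissible for $\lambda,\alpha_2>0$, $\alpha_1\ge0$: the connection and the tail are real, and $\partial_\lambda A>0$. The odd case has a similar property, which requires proof.

\begin{lemma}\label{L.PT}
Let $N$ be odd, $\lambda,\alpha_2>0$, $\alpha_1\ge0$, and let $S_\pm$ be the sectors (\ref{S}) for $\arg\beta=\pi/2$. Then $Q=\lambda-\alpha_1y^M-i\alpha_2y^N$ is admissible, with $-\pi/(2N)\le\arg b<0$ and $a=-\bar b$. The tails make an angle larger than $2\pi/3$ with the connection, and $\partial_\lambda A>0$. If $\alpha_1=0$ the tails can be taken radial.
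\end{lemma}
\pf
Write $V=\lambda-Q$ and $y=\varrho e^{-i\chi}$, so that
\begin{equation}\label{ImQ}
\im Q=\alpha_1\varrho^M\sin M\chi-\alpha_2\varrho^N\cos N\chi .
\end{equation}
Let $\Gamma$ be the curve from $0$ to $\infty$ in $0\le\chi\le\pi/(2N)$ on which this vanishes. If $\alpha_1>0$, then $\varrho$ increases with $\chi$ on $\Gamma$. If $\alpha_1=0$, then $\Gamma$ is the ray $\chi=\pi/(2N)$. On $\Gamma\setminus\{0\}$ we have $V>0$, and
$$
V'=\frac{MV+(N-M)i\alpha_2y^N}{y}
$$
has argument in $(0,\pi/2)$. Hence $V$ increases from $0$ to $\infty$ along $\Gamma$, while $\re y$ increases and $\im y$ decreases. Let $b\in\Gamma$ be the point where $V=\lambda$. The part of $\Gamma$ beyond $b$ is progressive and ends in $S_+$. It will be the tail.

By a positive dilation and a positive factor we may assume $\lambda=1$ and $b=e^{-i\theta}$. Then
$$
\alpha_1e^{-iM\theta}+\alpha_2e^{i(\pi/2-N\theta)}=1 .
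$$
The two terms form an acute angle, so $\alpha_1\le\cos M\theta$ and $\alpha_2\le1$.

Let $L$ be the segment which leaves $b$ in the direction $13\pi/12$ and ends on the imaginary axis. With $\theta'=\theta+\pi/12$, its equation is
$$
\varrho=\frac{\sin\theta'}{\sin(\chi+\pi/12)}\le1,\qquad \theta\le\chi\le\pi/2 .
$$
Let $T$ be the compact region bounded by $\Gamma$, $L$ and the imaginary axis. We claim that
\begin{equation}\label{arg}
Q\ne0,\qquad -\pi/6<\arg Q<\pi\qquad\hbox{on } T\setminus\{b\}.
\end{equation}
On the arc of $\Gamma$ before $b$ we have $Q>0$. At the other points of $T$ with $\chi<\min(\pi/M,3\pi/(2N))$, formula (\ref{ImQ}) gives $\im Q>0$. For $N=3$ there remains only the imaginary axis, where $Q>0$.

Let $N\ge5$, so that $\theta'\le11\pi/60$. If $j\ge4$, $y\in T$ and $\chi\ge\theta+\pi/(2j)$, the convexity of the cotangent gives
$$
\log\frac1\varrho\ \ge\int_{\theta'}^{\theta'+\pi/(2j)}\cot t\,dt\ \ge\ \frac{\pi}{2j}\cot\Big(\frac{11\pi}{60}+\frac{\pi}{16}\Big)>\frac{\pi}{2j},
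$$
so that $\varrho^j<1/4$. If $\chi>\pi/M$, then $M\ge4$, and the choice $j=M$ gives $|Q-1|<1/2$. If $3\pi/(2N)\le\chi\le\pi/M$, then $1-\alpha_1y^M$ has argument in $[0,\pi/2)$. Moreover, since $\alpha_1\le\cos M\theta$,
$$
|1-\alpha_1y^M|\ge|1-\alpha_1\varrho^Me^{-iM\theta}|\ge|1-\alpha_1e^{-iM\theta}|=\alpha_2 .
$$
The choice $j=N$ now gives $|Q/(1-\alpha_1y^M)-1|<1/4$. This proves (\ref{arg}).

Take $w=\int_b^y\sqrt Q$ in $T$, with the principal root. Apart from the point $b$, we have $\im w>0$ on $\Gamma\cap T$ and, by (\ref{arg}), $\im w<0$ on $L$. Put $\delta=\arg V'(b)$. One trajectory leaves $b$ in the direction $\pi-\delta/3$, which points into $T$. It must leave $T$, because $w$ is bounded there and $Q$ has no other zero in $T$. It can only do so through the imaginary axis. There $Q>0$, so the trajectory meets the axis orthogonally, and its image under $y\mapsto-\bar y$ completes it to a connection from $b$ to $a=-\bar b$.

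The tail leaves $b$ in the direction $-\delta$. Its angle with the connection is $\pi-2\delta/3>2\pi/3$. The tail at $a$ is its mirror image. Finally, deforming the connection onto $\Gamma$ and its mirror image, we get $\partial_\lambda A=\int_0^bQ^{-1/2}\,d(\re y)>0$, the integral being taken along $\Gamma$.
\qed

\noindent{\it Proof of Theorem \ref{T.2}.}
Let $|E|\ge R|\beta|^{-\mu}$ with $R$ large. Put $x=\ell y$, where $|\ell|=|E/\beta|^{1/N}$ and $\arg\ell=(\varphi_0-\arg\beta)/(N+2)$. We obtain (\ref{Q}), with the sectors corresponding to $\arg\beta=\varphi_0$ and with
$$
k^2=|E\ell^2|,\qquad Q=e^{i\omega}-e^{i\varphi_0}y^N+o(1),\qquad \omega=\arg(E\ell^2)\in[-\pi,\pi].
$$
Here $o(1)$ is a polynomial of degree less than $N$. As $R\to\infty$ its coefficients tend to $0$ and $k\to\infty$, uniformly in $\beta\in\Omega_r$, because $|\ell|\to\infty$ and $|\ell|^M/|E|\le R^{-(N-M)/N}$.

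We check that Lemma \ref{L.wkb}(a) applies to $Q_0=e^{i\omega}-e^{i\varphi_0}y^N$ if $\omega\ne0$. In the even case the positive half-line is progressive.

In the odd case let first $|\omega|>\pi/(N+2)$. We can choose $\theta$ with $|(N+2)\theta|<\pi/2$ and $\cos(\omega-N\theta)<0$. The line $y=te^{i\theta}$ joins $S_-$ to $S_+$. Where $Q_0\dot y^2$ is real on this line, it equals $\cos(\omega-N\theta)/\cos((N+2)\theta)<0$. So the line is progressive.

Let now $0<|\omega|\le\pi/(N+2)$. The substitution $y=e^{i\omega/N}z$ turns $\sqrt{Q_0}\,dy$ into $e^{i\vartheta}\sqrt{1-iz^N}\,dz$, with $0<|\vartheta|\le\pi/(2N)$. Consider the connection and the radial tails of $1-iz^N$ given by Lemma \ref{L.PT}. On the connection $\sqrt{1-iz^N}\,dz$ is real. On the tails it makes the angle $\pi/2-\pi/(2N)>|\vartheta|$ with the real axis. Thus all three arcs are progressive for $Q_0$, and the rotated tails still end in $S_\pm$. Remark \ref{R.geo}(I) joins the arcs into one progressive path.

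For $\omega=0$ the polynomial $Q_0$ is admissible. By compactness, for large $R$ the eigenvalues under consideration lie in an arbitrarily narrow sector about $\omega=0$, and (\ref{BS}) holds in a fixed sector. There
$$
kA=\hbox{const}\cdot k\,e^{i\omega(N+2)/(2N)}(1+o(1)),\qquad k=|E|^{(N+2)/(2N)}|\beta|^{-1/N},
$$
with a positive constant. By Cauchy's estimates $kA$ is a univalent function of $E$ in a smaller sector. By Rouch\'e's theorem every zero of (\ref{BS}) satisfies $u=\pi n+O(1/k)$ for an integer $n$, and each $n$ in the range of $u/\pi$, away from its boundary, gives exactly one simple zero. We call it $\E_n(\beta)$. Being simple and uniquely determined, it is holomorphic and single-valued in $\beta$. The theorem follows, since $k$ is a constant multiple of $|\beta|^{-\nu}$ when $|E|=R|\beta|^{-\mu}$.
\qed

Let $\Sigma=\{(\beta,E)\in\Omega_r\times\C:D=0\}$. By Theorem \ref{T.2}, above any annulus $r'<|\beta|<r$ with $r'>0$ the curve $\Sigma$ is the disjoint union of the graphs of the $\E_n$, $n>c_1(r')^{-\nu}$, and of a bounded part. The bounded part is a finite branched covering. Therefore all the eigenvalues can be continued along every path in $\Omega_r$ which avoids a discrete set, and their singularities are algebraic.

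Fix $\beta_0$ outside this set. The closed paths define a group $G$ of permutations of the infinite set of eigenvalues of $H(\beta_0)$. Each element of $G$ moves only finitely many of them. The orbits of $G$ correspond to the irreducible components of $\Sigma$.

The next lemma will allow us to disregard finitely many levels. Its proof starts from the half-plane property of the numerical range, used in \cite{Sim,Ca}.

\begin{lemma}\label{L.fin}
The group $G$ has no finite orbit.
\end{lemma}
\pf
A finite orbit contains no $\E_n$ with $n$ large. By Theorem \ref{T.2} its branches are $O(|\beta|^{-\mu})$ as $\beta\to0$. Their elementary symmetric functions are thus holomorphic on $\Omega_r$, with at most a pole at the origin. Hence there is a convergent Puiseux series $E(\beta)$, with finitely many negative powers, which is an eigenvalue for all small $\beta\in\LL$.

For $0<\arg\beta<\pi$ let $\psi_\beta\in L^2(\R)$ be a normalized eigenfunction, and let $e_0$ be the lowest eigenvalue of $H(0)$. Then
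$$
E(\beta)=\langle\psi_\beta,H(0)\psi_\beta\rangle+\beta\langle\psi_\beta,W\psi_\beta\rangle,
\qquad\hbox{so that}\qquad \im\frac{E(\beta)-e_0}{\beta}\le0 .
$$
If the leading power of $E$ were negative, the argument of this quotient would vary by more than $\pi$ on small half-circles. Therefore $E(\beta)$ has a finite limit $e$ at $0$.

Let $\beta\to0$ along $\arg\beta=\pi/2$. Then $\langle\psi_\beta,H(0)\psi_\beta\rangle=\re E(\beta)$ is bounded, so the $\psi_\beta$ form a precompact set in $L^2$. Each limit point is a normalized eigenfunction of $H(0)$ with eigenvalue $e$. Let $\phi_K(\beta)$ and $e_K(\beta)$ be the \RS\ polynomials of order $K$ of this simple eigenvalue. Their coefficients are real Schwartz functions and real numbers, and $(H(\beta)-e_K)\phi_K=O(\beta^{K+1})$ in $L^2$. Integration by parts gives
$$
(E(\beta)-e_K(\beta))\int\psi_\beta\,\phi_K\,dx=O(\beta^{K+1}),
$$
and the integral stays away from zero. Thus the Puiseux series is the \RS\ series. In particular $E(\beta)$ is real for $\arg\beta=\pi$.

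For such $\beta$ the equation is real, so $\im(\bar\psi\psi')$ is constant on $\R$. For an eigenfunction this constant is zero, by the decay at $-\infty$ or by parity. On the other hand the positive axis is a boundary ray of $S_+$, on which the asymptotic expansions of $\psi_+$ and $\psi_+'$ are still valid (\cite{Sib}, Ch.~2). They show that $\psi_+$ is a single travelling wave at $+\infty$, so the constant is not zero. This is a contradiction.
\qed

\section{A path from large energies to the top of the barrier}

In this section we consider
\begin{equation}\label{Qg}
Q=\lambda-y^M-gy^N,\qquad (g,\lambda)\in\LL\times\C,
\end{equation}
with the sectors (\ref{S}) for $\arg\beta=\arg g$. The map $(g,\lambda)\mapsto(t^{M-N}g,t^M\lambda)$, $t>0$, amounts to a dilation. It preserves the notions of Definition \ref{D.adm} and multiplies $A$ and $B$ by $t^{(M+2)/2}$.

\begin{theorem}\label{T.3}
Let $\delta>0$ and $0<\sigma<1$. There is a continuous path $P_t=(g_t,\lambda_t)$, $0\le t\le1$, along which $a$, $b$ and their connection vary continuously, such that:
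\begin{itemize}
\item[(a)] $\arg g_0=\varphi_0$, $|g_0|>1/\delta$, $\lambda_0>0$, and the connection at $t=0$ is the real one or that of Lemma \ref{L.PT};
\item[(b)] $A=1$ and $\partial_\lambda A\ne0$ along the path, and $P_t$ is admissible for $t<1$;
\item[(c)] $P_1$ is a junction with $|\arg g_1-\pi|<\delta$. At $P_1$ the functions $A,B$ are local coordinates and $\partial_\lambda B/\partial_\lambda A\notin\R$. Moreover $\im B(P_t)\ne0$ for $t<1$ close to $1$;
\item[(d)] there is a second path $(g_t,\lambda_t')$, starting as in (a), which is admissible for all $0\le t\le1$, with $A=\sigma$ and $\partial_\lambda A\ne0$.
\end{itemize}
\end{theorem}

We first construct the last part of the path. Let $\eta=\pi/(2(N+2))$ and $V_0=y^M-y^N$. On the positive axis $V_0$ has its maximum $\lambda_*$ at $y_*=(M/N)^{1/(N-M)}$. Since $Ny^N\ge My^M$ for $y\ge y_*$, we have
\begin{equation}\label{pos}
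-V_0^{(j)}(y)>0\qquad (y\ge y_*,\ 2\le j\le N).
\end{equation}
Put $q=-V_0''(y_*)/2$.

\begin{lemma}\label{L.real}
For $g=e^{i\pi}$ and $0<\lambda<\lambda_*$ the polynomial (\ref{Qg}) is admissible, with a real connection, and $\partial_\lambda A>0$.
\end{lemma}
\pf
Let $b<c$ be the positive zeros of $Q=\lambda-V_0$. In the odd case let $a$ be the negative zero, with the real half-line to its left as a tail. The connection is $[a,b]$, and $\partial_\lambda A=\frac12\int_a^bQ^{-1/2}>0$. The interval $(b,c)$ is progressive.

By (\ref{pos}) the Taylor coefficients of $Q$ at $c$ of orders $1,\dots,N$ are positive. On the ray $y=c+te^{-i\eta}$ every term of $Q\dot y^2$ therefore lies in the open lower half-plane. So this ray is progressive, and it ends in $S_+$. By Remark \ref{R.geo}(I) the interval and the ray give a tail at $b$.
\qed

\begin{lemma}\label{L.top}
For small $\rho>0$ the point $(e^{i\pi},\lambda_*-q\rho^2)$ is joined to a junction by a path whose other points are admissible. The path shrinks to $(e^{i\pi},\lambda_*)$ as $\rho\to0$. Along it $\partial_\lambda A\ne0$, and $\im B\ne0$ except at the junction. At the junction $A,B$ are local coordinates and $\partial_\lambda B/\partial_\lambda A\notin\R$.
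\end{lemma}
\pf
For $0\le\tau\le0.51\pi$ put $\tilde\lambda=\lambda_*-q\rho^2e^{-i\tau}$. All estimates below refer to $\rho\to0$ and are uniform in $\tau$. The zeros of $\tilde\lambda-V_0$ near $y_*$ are
$$
b=y_*-\rho e^{-i\tau/2}+O(\rho^2),\qquad c=y_*+\rho e^{-i\tau/2}+O(\rho^2).
$$
Let $a$ be the continuation of the point $a$ of Lemma \ref{L.real}. The integral $I=\int_a^b(\tilde\lambda-V_0)^{1/2}dy$ tends to a positive limit. Put $\kappa=|I|/I=e^{i(M+2)\alpha/2}$, with $\alpha=o(1)$, and define
$$
g=e^{i\pi-i(N-M)\alpha},\qquad \lambda=e^{iM\alpha}\tilde\lambda .
$$
The rotation $y\mapsto e^{i\alpha}y$ turns $Q\,dy^2$ into $\kappa^2(\tilde\lambda-V_0)\,dy^2$. We work in the rotated variable, in which $A=\kappa I>0$. Note that $\alpha=0$ at $\tau=0$.

{\it The connection from $b$ to $a$.} Fix a small $t_0>0$ and consider the cone $y=b-te^{i\chi}$, $0<t\le t_0$, $|\chi|\le\pi/8$. There
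$$
Q=q\,(y-b)(y-c)\,(1+O(t_0)+o(1)).
$$
Along the ray of angle $\chi$ the argument of $Q\dot y^2$ thus lies between $4\chi$ and $3\chi-\tau/2$, up to a small error. It belongs to $(0,\pi)$ for $\chi=\pi/8$ and to $(-\pi,0)$ for $\chi=-\pi/8$. Hence $\im\int_b^y\sqrt Q$ has opposite signs on the two sides of the cone.

The trajectory which leaves $b$ with $\chi=\tau/6+o(1)$ must then exit through the arc $t=t_0$. On this arc $\int_b^y\sqrt Q$ converges to $\int_{y_*}^y(\lambda_*-V_0)^{1/2}$, which is real only on the real axis. So the exit point tends to $y_*-t_0$. From there the trajectory follows the real axis to a neighbourhood of $a$. Since $A$ is real it reaches $a$, as in Remark \ref{R.geo}(II). In the odd case the tail at $a$ persists.

{\it The arc from $b$ to $c$.} In the variable $z=(y-y_*)/\rho$ the differential $Q\,dy^2/(q\rho^4)$ converges to $(z^2-e^{-i\tau})\,dz^2$. For the limit, the argument is constant on the segment between the zeros. Apply Remark \ref{R.geo}(II) to $Q$ multiplied by a suitable constant phase. We obtain an arc $J$ from $b$ to $c$, with direction $-\tau/2+o(1)$, on which $\sqrt Q\,dy$ has constant argument. Its integral is
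$$
B=\pm\frac{i\pi}{2}\sqrt q\,\rho^2e^{-i\tau}(1+o(1)).
$$
Let $\tau_*=\pi/2+o(1)$ be the first value of $\tau$ for which $B$ is real. Then $J$ is progressive for $\tau<\tau_*$, and it is a connection for $\tau=\tau_*$. The angle at $b$ between $J$ and the first connection is $\pi$ at $\tau=0$, and it can equal $2\pi/3$ only if $J$ is a trajectory. It therefore exceeds $2\pi/3$ for $\tau<\tau_*$.

{\it The ray from $c$.} The first Taylor coefficient of $Q$ at $c$ has argument $-\tau/2+o(1)$. By (\ref{pos}) the higher ones have argument $o(1)$. As in Lemma \ref{L.real}, the ray $c+te^{-i\eta}$ is progressive and ends in $S_+$. Its angle with $J$ is $\pi-|\tau/2-\eta|+o(1)>2\pi/3$.

Thus $Q$ is a junction at $\tau=\tau_*$. For $\tau<\tau_*$, Remark \ref{R.geo}(I) joins $J$ and the ray into a tail at $b$, so $Q$ is admissible.

{\it The derivatives.} Differentiation under the integral sign gives
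$$
\partial_\lambda A=\frac{\log(1/\rho)}{2\sqrt q}\,(1+o(1)),\qquad \partial_\lambda B=\pm\frac{i\pi}{2\sqrt q}\,(1+o(1)).
$$
Their ratio is not real. By Euler's identity for the dilations, the Jacobian of $(A,B)$ is a nonzero multiple of $A\,\partial_\lambda B-B\,\partial_\lambda A$. The first term has a nonzero limit, and the second is $O(\rho^2\log(1/\rho))$.
\qed

\noindent{\it Proof of Theorem \ref{T.3}.}
The path consists of four pieces.

On the first piece $\arg g=\varphi_0$, and $|g|$ decreases from a large value to a small one. By Lemma \ref{L.PT} and the observation preceding it, every $\lambda>0$ is admissible and $\partial_\lambda A>0$. By scaling, $A$ ranges over $(0,\infty)$. We determine $\lambda$ by $A=1$.

On the second piece $|g|$ is small and fixed, and $\varphi=\arg g$ increases from $\varphi_0$ to $\pi$. On compact sets $Q$ is close to $\lambda-y^M$. The implicit function theorem gives a solution $\lambda$ of $A=1$, close to a positive constant, with $\partial_\lambda A\neq0$. By uniqueness it is real at both ends. The connection exists by Remark \ref{R.geo}(II).

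To find a tail, expand $-Q\dot y^2$ in powers $t^j$ on the ray $y=b+te^{-i\eta}$. As $|g|\to0$ the arguments of the terms tend to
$$
-(j+2)\eta\quad(1\le j\le M),\qquad\qquad \varphi-(j+2)\eta\quad(M<j\le N).
$$
These numbers lie in a closed subinterval of $(-\pi,\pi)$ of length at most $\pi-\eta$. So the sum is not in $(-\infty,0]$. The ray is therefore progressive, and it is a tail ending in $S_+$. In the odd case we use at $a$ the ray $y=a-t$, which ends in $S_-$. For this ray the limiting arguments are $0$ and $\varphi-\pi\in[-\pi/2,0]$.

The third and fourth pieces are given by Lemmas \ref{L.real} and \ref{L.top}, after the dilations which make $A=1$. This proves (a), (b) and (c).

For (d), the equation $A=\sigma$ is solved in the same way on the first two pieces, provided $|g|$ is small enough on the second one. On the third piece it is solved by a smaller positive $\lambda$, since $A$ increases with $\lambda$. As $\rho\to0$ the values of $g$ on the fourth piece tend to the point $g_*$, $\arg g_*=\pi$, for which $A=1$ at the top of the barrier. The solution of $A(g_*,\lambda)=\sigma$ lies strictly below the top, so it is admissible. For small $\rho$ we conclude by the implicit function theorem and Remark \ref{R.geo}(II).
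\qed

\section{Exchange of the levels and proof of the main theorem}

We begin with the curve defined by the main term of (\ref{J}).

\begin{lemma}\label{L.model}
Let $\xi_1,\xi_2$ be independent linear forms in $(s,z)\in\C^2$, whose coefficients of $z$ are nonzero and have a non-real ratio. The curve ${\cal C}:\ e^{\xi_1}+e^{\xi_2}=1$ is smooth and connected. Its projection to the $s$-plane has critical points, all of them simple. Every permutation of finitely many points of a regular fibre is produced by a closed path avoiding the critical values.
\end{lemma}
\pf
The function $X=e^{\xi_1}$ makes ${\cal C}$ a covering of $\C\setminus\{0,1\}$. Loops around $0$ and $1$ add $2\pi i$ to $\xi_1$ and $\xi_2$ respectively. Hence ${\cal C}$ is connected.

Write $s=d_1\xi_1+d_2\xi_2$. Then $d_1/d_2\notin\R$, and on ${\cal C}$
$$
ds=\Big(\frac{d_1}{X}-\frac{d_2}{1-X}\Big)dX .
$$
This vanishes, simply, only for $X=d_1/(d_1+d_2)$. So the critical values form a translate of the lattice $2\pi i(d_1\Z+d_2\Z)$, with exactly one critical point above each of them.

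If $s$ is bounded and $z\to\infty$ on ${\cal C}$, then $(\re\xi_1,\re\xi_2)\to\infty$, so $X$ approaches $\{0,1,\infty\}$. One of $\xi_1,\xi_2,\xi_1-\xi_2$ is then close to the discrete set $\pi i\Z$. Each of these forms has a nonzero coefficient of $z$. Therefore every connected component of the part of ${\cal C}$ above a disk is bounded, and is a finite branched covering of the disk.

It follows that the monodromy group is transitive and is generated by transpositions. Such a group contains all transpositions.
\qed

We return to $H(\beta)$. Given a large integer $n$, put
\begin{equation}\label{scal}
k=\pi n=\varepsilon^{-(M+2)/2},\qquad x=y/\varepsilon,\qquad \beta=\varepsilon^{N-M}g,\qquad E=\varepsilon^{-M}\lambda .
\end{equation}
The eigenvalue equation becomes (\ref{Q}) with
$$
Q=\lambda-\varepsilon^MU(y/\varepsilon)-g\,\varepsilon^NW(y/\varepsilon).
$$
This polynomial converges to (\ref{Qg}) as $n\to\infty$. Its integrals $A_\varepsilon,B_\varepsilon$ converge to $A,B$, with their derivatives in $(g,\lambda)$. From now on $u=kA_\varepsilon-\pi\gamma$ and $v=kB_\varepsilon-\pi/2$. A compact set of values of $g$ corresponds to a subset of $\LL_r$ when $n$ is large.

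Fix a path $P_t$ as in Theorem \ref{T.3}. Let ${\cal N}$ be a neighbourhood of $P_1$ which is a small bidisk of fixed size in the coordinates $A_\varepsilon,B_\varepsilon$, and on which (\ref{J}) holds. We shall use two descriptions of $\Sigma$ in ${\cal N}$.

\medskip\noindent{\it The sheets.} Fix a small $h>0$, and let $m=n+o(n)$ be an integer. If $|Y|\le h$, Rouch\'e's theorem shows that (\ref{J}) has exactly one zero $u$ with $|u-\pi m|<1$, and that $u=\pi m+O(h)$. Thus $\Sigma$ contains a smooth sheet $\Sigma_m$, which is a graph over the convex set of those $v$ with $|Y|\le h$. Since $\partial_\lambda A\ne0$ and $h$ is small, the eigenvalues on this sheet are simple.

\medskip\noindent{\it The limiting curve.} Let $(g^n,\lambda^n)\to P_1$ be points at which $u,v\in\pi\Z$, and put
\begin{equation}\label{zoom}
g=g^n+s/k,\qquad \lambda=\lambda^n+z/k .
\end{equation}
Then (\ref{J}) converges, locally uniformly on $\C^2$, to $e^{\xi_1}+e^{\xi_2}-1$, where
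$$
\xi_1=\pm2i\,(s\,\partial_gA+z\,\partial_\lambda A),\qquad \xi_2=\pm2i\,(s\,\partial_gB+z\,\partial_\lambda B),
$$
the derivatives being taken at $P_1$. By Theorem \ref{T.3}(c), Lemma \ref{L.model} applies. By Hurwitz's theorem, any compact path on ${\cal C}$ which avoids the critical points is approximated, for large $n$, by a unique path of simple eigenvalues above the same path in $s$.

\begin{lemma}\label{L.arr}
Let $\delta$ in Theorem \ref{T.3} be small, and let $n\to\infty$.
\begin{itemize}
\item[(a)] If $m=n+o(n)$, the continuation of $\E_m$ along $g_t$ remains simple and reaches $\Sigma_m$ at a fixed time $t_1<1$.
\item[(b)] The continuation of $\E_n$ can be prolonged on $\Sigma_n$, along $g_t$ and then along a segment of length $o(1)$, up to a first point at which $|Y|=h$. This point tends to $P_1$. For a suitable choice of $(g^n,\lambda^n)$ it remains bounded in the coordinates (\ref{zoom}).
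\end{itemize}
\end{lemma}
\pf
(a) Choose $t_1$ so that $P_t$ lies well inside ${\cal N}$, and $\im B(P_t)\neq0$, for $t_1\le t<1$. Cover the path $P_t$, $t\le t_1$, by finitely many neighbourhoods in which (\ref{BS}) holds. Since $A=1$ and $\partial_\lambda A\ne0$, there is a unique simple eigenvalue $\lambda=\lambda_t+o(1)$ with $u=\pi m+o(1)$, and it depends continuously on $t$. At $t=0$ we have $n|\beta|^\nu=|g_0|^\nu/\pi$, which is large. Thus the eigenvalue is $\E_m$, by the construction in Theorem \ref{T.2}.

At $t=t_1$ it is also a zero of (\ref{J}), and $X=1+o(1)$. Since $\im B(P_{t_1})\neq0$, the number $|Y|$ is either exponentially large or exponentially small. The first alternative contradicts (\ref{J}). So the eigenvalue lies on $\Sigma_m$.

(b) Choose a point $(g^0,\lambda^0)=P_1+o(1)$ with $u=\pi n$ and $v$ real. Let $g$ follow $g_t$ up to $t=1$ and then the segment to $g^0$. Suppose that $|Y|<h$ all along. At the end we would have $k(\lambda-\lambda^0)=O(h)$, hence $\im v=O(h)$ and $|Y|=1+O(h)$. This is impossible for small $h$.

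For $t$ in a compact subset of $[t_1,1)$ the number $Y$ is exponentially small, so the first point with $|Y|=h$ tends to $P_1$. There $\im u$ and $\im v$ are bounded. We take for $(g^n,\lambda^n)$ a nearest point with $u,v\in\pi\Z$.
\qed

\begin{lemma}\label{L.trans}
The group $G$ is transitive.
\end{lemma}
\pf
By Lemma \ref{L.arr}(a), $\E_n$ and $\E_{n+1}$ continue to $\Sigma_n$ and $\Sigma_{n+1}$. In the coordinates (\ref{zoom}), centred at a point with $u=\pi n$, each of these two sheets contains points converging to a non-critical point of ${\cal C}$. Join the two limit points by a path on ${\cal C}$ which avoids the critical points. For every large $n$ it gives a continuation from $\Sigma_n$ to $\Sigma_{n+1}$.

Hence all the $\E_n$ with $n$ large belong to one orbit. By Theorem \ref{T.2} the complement of this orbit is finite. By Lemma \ref{L.fin} it is empty.
\qed

We have no information on crossings which may occur, for the same $\beta$, away from the junction. For this reason the transpositions of Lemma \ref{L.model} do not directly give transpositions in $G$. We use instead the following lemma.

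\begin{lemma}\label{L.prim}
The group $G$ is primitive.
\end{lemma}
\pf
Suppose that $G$ preserves a non-trivial partition into blocks. By transitivity each block is moved to a disjoint one by some element of $G$, and this element moves only finitely many points. So all the blocks have the same finite size $d\ge2$. By continuation the partition is defined above every regular $\beta$, and it is preserved along all paths.

There are infinitely many blocks. Hence there is a sequence of pairs of integers $n'<n''$, with $n'\to\infty$, such that $\E_{n'}$ and $\E_{n''}$ lie in one block. We may assume that $n'/n''\to\sigma\in[0,1]$.

We shall continue the pair until one of its members, which we call {\em active}, converges along a subsequence to a non-critical point of ${\cal C}$. After a small shift of $s$ we may assume that this point is in a regular fibre. By Lemma \ref{L.model} there are then $d$ fixed loops in the $s$-plane which carry it to $d$ different points. We show that the loops can be chosen so that the other member returns to itself. Its block then has at least $d+1$ elements, which is a contradiction. Throughout, the paths are displaced slightly to avoid the branch points of the remaining eigenvalues.

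If $\sigma=0$, use (\ref{scal}) with $n=n'$, and make $\E_{n'}$ active by Lemma \ref{L.arr}. On all the paths involved $n''|\beta|^\nu\to\infty$. So $\E_{n''}$ is single-valued there, by Theorem \ref{T.2}.

If $0<\sigma<1$, use Theorem \ref{T.3} with this $\sigma$ and with $\delta$ small enough. Take $n=n''$, and make $\E_{n''}$ active. As in the proof of Lemma \ref{L.arr}(a), $\E_{n'}$ follows the path of Theorem \ref{T.3}(d). By (\ref{BS}) it is then holomorphic in a fixed neighbourhood of $g_1$. This neighbourhood contains the loops for large $n$.

If $\sigma=1$, take $n=n''$. By Lemma \ref{L.arr}(a) the two eigenvalues reach $\Sigma_{n'}$ and $\Sigma_{n''}$. Follow the path of Lemma \ref{L.arr}(b), and stop as soon as one of the two has $|Y|=h$. This one is declared active. As in that lemma it tends to $P_1$, and we centre (\ref{zoom}) near it. Along a subsequence, the value of $Y$ at the other eigenvalue either tends to $0$ or stays away from $0$.

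In the first case $Y$ remains $o(1)$ on the sheet of that eigenvalue while $s$ varies in any fixed disk. The eigenvalue is therefore holomorphic in the disk, and it returns to itself along the loops.

In the second case $\im u$ and $\im v$ are bounded at both eigenvalues. For fixed $g$ the map $\lambda\mapsto(\im A_\varepsilon,\im B_\varepsilon)$ is uniformly bi-Lipschitz near $P_1$, because $\partial_\lambda B/\partial_\lambda A\notin\R$. So the two values of $\lambda$ differ by $O(1/k)$. Along a further subsequence the two eigenvalues converge to points of the same fibre of ${\cal C}$. These points are distinct, because the values of $u$ differ by more than $1$. By Lemma \ref{L.model} the $d$ loops can be chosen to fix the second point.
\qed

\noindent{\it Proof of Theorem \ref{T.1}.}
We use the Jordan-Wielandt theorem (\cite{DM}, Theorem 3.3D): if a primitive permutation group of an infinite set contains an element, other than the identity, which moves only finitely many points, then it contains every even permutation of finitely many points. By Lemmas \ref{L.trans} and \ref{L.prim} it applies to $G$.

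The group of these even permutations is equal to its commutator subgroup. A product of commutators of loops in $\Omega_r$ has winding number zero, so it lifts to a closed path in $\LL_r$. This proves the first assertion of (ii). The second follows, because an injection of a finite subset into an infinite set extends to an even permutation of finitely many points. Statement (i) follows from (ii) and from the description of $\Sigma$ given before Lemma \ref{L.fin}.

For (iii), put $F=e^{\xi_1}+e^{\xi_2}-1$. At a critical point of ${\cal C}$ we have $F=F_z=0$ and $F_sF_{zz}\ne0$. This is a non-degenerate solution of the system $F=F_z=0$, so it persists for (\ref{J}) when $n$ is large. It gives a square-root branch point at
$$
\beta=(\pi n)^{-1/\nu}\,(g_1+o(1)),
$$
and $|\arg g_1-\pi|<\delta$ by Theorem \ref{T.3}(c).
\qed

\noindent{\it Proof of Corollary \ref{C.1}.}
(a) By \cite{GGS,CGM} the Borel-Leroy sum is an eigenvalue of $H(\beta)$ on an open set of values of $\beta$. It suffices to apply Theorem \ref{T.1}(i) with $r$ arbitrarily large.

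(b) Let $\Pi(\beta;E^1,\dots,E^m)=0$ be a polynomial relation between distinct branches, with coefficients meromorphic on $\LL_r$. Take $\beta_0$ as in Theorem \ref{T.1}(ii), and not a pole of the coefficients. By continuation, $\Pi(\beta_0;\cdot)$ vanishes at every $m$-tuple of distinct eigenvalues. It thus vanishes on a product of $m$ disjoint infinite sets, and so it is the zero polynomial. Since such points $\beta_0$ are dense, $\Pi=0$.
\qed

\begin{remark}
\begin{enumerate}
\item {\rm The lower order terms of $U$ and $W$ disappear in the scaling limits, and the reality of their coefficients is used only in Lemma \ref{L.fin}. For complex coefficients the proof of Lemma \ref{L.trans} still shows that all but finitely many levels are branches of one function.}
\item {\rm Two questions are not settled here. We do not decide whether $G$ also contains odd permutations. Nor do we treat even $N$ without the symmetry $x\mapsto-x$, where the scaled potential has two barriers of equal height and (\ref{J}) has to be replaced by a condition involving four turning points.}
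\end{enumerate}
\end{remark}

\end{document}
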